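\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\hh}{\mathcal H}
\newcommand{\cc}{\mathcal C}
\newcommand{\pp}{\mathcal P}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Po}{\operatorname{Po}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\tb}{{\scriptsize\textbullet}}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem*{ques}{Question}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newtheorem*{Notation}{Notation}
\numberwithin{equation}{section}

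\begin{document}

\title[Slope gaps in large genus]{The gap distribution of slopes in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the gap distribution for slopes of saddle connections on a typical
translation surface tends to the exponential law as the genus grows. The
convergence is in total variation, with a power saving, and is uniform over all
non-hyperelliptic components of all strata. It follows from a Poisson
approximation for short holonomy vectors, which in the principal stratum holds up
to the optimal power of the genus. The method allows zeros of any order, and
covers the minimal stratum, where every saddle connection is closed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random translation surfaces}

A \emph{translation surface} $X$ is a compact Riemann surface with a nonzero
holomorphic one-form $\omega$. Let $g\ge2$ be its genus, and let
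$\kappa=(m_1,\dots,m_s)$ list the orders of the zeros. In the flat metric, the
$i$th zero is a cone point of angle $2\pi k_i$, where $k_i=m_i+1$. The surfaces
with given $\kappa$ form a \emph{stratum} $\hh(\kappa)$. A \emph{random} surface
in a stratum, or in a component, is chosen by Masur-Veech measure, and has area
one unless we say otherwise. Our estimates depend on $\kappa$ only through
$$
n=\sum_i k_i=2g-2+s
\qquad\text{and}\qquad
D=\sum_i\min(k_i^2/n,\,1).
$$
Here $2g-1\le n\le 4g-4$, and $1\le D\le\min(s,\,\max_i k_i,\,\sqrt n)$. For
example, $D=1$ in the minimal stratum $\hh(2g-2)$, and $D\le2$ in the principal
stratum $\hh(1,\dots,1)$.

\subsection{Saddle connections and slopes}

A \emph{saddle connection} is a straight segment $\gamma$ which joins two zeros,
possibly equal, and contains no other zero. Its \emph{holonomy} is
$\int_\gamma\omega\in\C$. We write $\La(X)$ for the set of holonomies of oriented
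saddle connections. List the distinct scaled slopes
$$
\Bigl\{\frac{n^2}{2}\cdot\frac yx:\ x+iy\in\La(X),\ 0<x\le1\Bigr\}
$$
in increasing order, as $\dots<s_0<s_1<\dots$. If $X$ is random in a component
$\cc$, they form a stationary point process on $\R$, because the horocycle flow
preserves the measure and translates slopes.

\subsection{Gap distributions}

The joint law of $d$ consecutive gaps is the probability measure on
$(0,\infty)^d$ given by
\begin{equation}\label{eq:palm}
\nu_d(J)=
\frac{\E\,\#\{i: s_i\in(0,1],\ (s_{i+1}-s_i,\dots,s_{i+d}-s_{i+d-1})\in J\}}
{\E\,\#\{i:s_i\in(0,1]\}}.
\end{equation}
It also describes individual surfaces. On almost every $X\in\cc$, the gaps between
directions of saddle connections of length at most $R$, multiplied by $n^2R^2/2$,
have limiting joint law $\nu_d$ as $R\to\infty$ (see Athreya-Chaika~\cite{AC} and
Fu-Sanchez~\cite[Theorem 2]{FS}).

Independent random directions would have independent exponential gaps.
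Athreya-Chaika-Leli\`evre~\cite{ACL} used this as a test of randomness, and
showed by an explicit computation that the golden L fails it. We show that typical
surfaces pass the test in the large genus limit, whatever the orders of their
zeros. Let $\TV$ denote total variation distance, and $\Exp$ the exponential law
of mean one.

\begin{Theorem}\label{theorem:main}
There is an absolute constant $C$ such that, for every non-hyperelliptic component
of every stratum and every integer $d\ge\log n$,
$$
\TV\bigl(\nu_d,\Exp^{\otimes d}\bigr)\le C\,(Dd^2/n)^{1/5}\log^2n .
$$
In particular, for every Borel set $J\subset(0,\infty)$,
$$
\Bigl|\,\nu_1(J)-\int_Je^{-x}\,dx\,\Bigr|\le C g^{-1/11}.
$$
\end{Theorem}

\begin{Remark}
Thus $g^{1/4-\epsilon}$ consecutive gaps are asymptotically independent in all
these components. If either the number of zeros or their orders stay bounded, the
same holds for $g^{1/2-\epsilon}$ consecutive gaps.
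\end{Remark}

\subsection{Short saddle connections}

Theorem~\ref{theorem:main} comes from a statement about the set $\La(X)$ itself.
Let $B_r=\{z\in\C:|z|<r\}$, let $B_r^+$ be its open upper half, and let $|E|$
denote the area of a planar set $E$.

\begin{Theorem}\label{theorem:poisson}
Let $X$ be random in a non-hyperelliptic component of $\hh(\kappa)$, and let $\Pi$
be a Poisson process of intensity $n^2$ on $\C$. For every Borel set
$E\subset B_r^+$ with $|E|\ge n^{-2}$,
$$
\TV\bigl(\La(X)\cap E,\ \Pi\cap E\bigr)
\le C\bigl(D\,n^3r^2|E|\log^5n\bigr)^{1/5},
$$
where $C$ is an absolute constant.
\end{Theorem}

\begin{Remark}
Taking $E=B^+_{t/n}$, we find that the probability that all saddle connections are
longer than $t/n$ tends to $e^{-\pi t^2/2}$, along any sequence of such components
with $g\to\infty$.
\end{Remark}

\begin{Remark}
If $D$ is bounded, the whole configuration $\La(X)\cap B_r^+$ is asymptotically
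Poisson for $r=g^{-3/4-\epsilon}$. The exponent $3/4$ cannot be improved. In the
principal stratum, triangles of saddle connections appear at the scale $g^{-3/4}$
\cite[Theorem 1.4]{CM}, while no three points of $\Pi$ satisfy $u+v=w$.
\end{Remark}

\subsection{Earlier work}

Masur-Rafi-Randecker~\cite{MRR} proved a Poisson limit theorem for lengths of
saddle connections at the scale $1/g$. They treat the principal stratum, and some
other strata dominated by zeros of small order. For these strata,
Fu-Sanchez~\cite{FS} obtained the limit theorem for slopes, and the exponential
law for a fixed number of gaps. These are the results closest to ours. Related
work concerns lengths of closed saddle connections~\cite{Zh}, clusters of simple
zeros~\cite{CM}, and Benjamini-Schramm limits for zeros of bounded
order~\cite{BRV}.

The method of~\cite{MRR,FS} is to collapse a saddle connection by moving one of
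its endpoints. This is not available when the two endpoints coincide, as they
always do in the minimal stratum. The holonomy is then an absolute period, and no
local surgery can change it. Zeros of large order also matter for billiards.
Infinitely many triangles unfold to surfaces with dense orbit in a
component~\cite{MW}, and a triangle whose angles are multiples of $\pi/q$, with $q$
prime, unfolds to a surface with at most three zeros.

\subsection{Strategy of proof}

We cut a surface into rectangles, whose heights form a flow on a trivalent graph.
A short saddle connection can be created by inserting one thin rectangle and
returning its height along a path in the graph. We prove that the graph is
almost an expander. Hence the path can be taken short, and can avoid all the other
short saddle connections. Comparing volumes shows that nearly every short saddle
connection arises in this way. Its holonomy is therefore nearly independent of the
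others, and we can resample the holonomies one at a time.

The rectangles are a variant of Veech's zippered rectangles~\cite{Ve1}. The surgery
is a version of the non-local constructions of~\cite{EMZ,MZ}, which are made there
in fixed genus. Proving expansion by comparing volumes follows
Mirzakhani~\cite{Mi}, and comparing a process with its Palm version is the idea
behind the Stein-Chen method~\cite{BHJ}.

\section{Strata, volumes, and Siegel-Veech constants}

\begin{Notation}
All constants $c$, $C$, and all implied constants, are absolute. We may assume
that $n$ is large, since otherwise the estimates are trivial.
\end{Notation}

\subsection{Prongs and framings}

A \emph{prong} is a germ of a ray leaving a zero. There are $n$ prongs in each
direction. Let $K$ be a disjoint union of flat cones of angles $2\pi k_i$. A
\emph{framing} of $X$ identifies the germs of $X$ at its zeros with those of $K$
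at its apexes, preserving directions. The number of framings is
$$
z(\kappa)=\prod_ik_i\ \prod_{j\ge1}\bigl(\#\{i:k_i=j\}\bigr)!\,.
$$

\subsection{Volumes}

Let $\Sigma$ be the set of zeros. Period coordinates take values in
$H^1(X,\Sigma;\C)\cong\C^{n+1}$, with Lebesgue measure normalized by the integer
lattice. On the space of framed surfaces, disintegrate this measure over the area
as $\int\mu_A\,dA$. Then $\mu_A$ has total mass $V(\kappa)A^n$, where $V(\kappa)$
is $\frac12\prod k_i$ times the usual Masur-Veech volume. Aggarwal's
theorem~\cite[Theorem 1.4]{Ag1} says that, uniformly in $\kappa$,
\begin{equation}\label{eq:vol}
V(\kappa)=2+O(1/g).
\end{equation}
In the appendices we also allow genus one and marked points ($k_i=1$). Adding a
marked point does not change $V$, so $V(\kappa)\le C$ in all cases.

Consider pairs $(X,\gamma)$ of a framed surface and an oriented saddle
connection. Disintegrating over both the area and the holonomy of $\gamma$ gives a
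measure $\mu^v$ on the pairs with area one and holonomy $v$. It satisfies
\begin{equation}\label{eq:campbell}
\int\sum_\gamma F(X,\gamma)\,d\mu_1(X)=\int_\C\int F\,d\mu^v\,dv
\qquad(F\ge0).
\end{equation}
The class of $\gamma$ is primitive, so $\mu^v$ is also normalized by the integer
lattice. Once framings are forgotten, the family $\mu^v$ is equivariant under
rotations.

\subsection{Components}\label{subsec:components}

If all the $m_i$ are even, the parity of the spin structure divides $\hh(\kappa)$
into two \emph{classes}. Otherwise we regard $\hh(\kappa)$ as a single class. The
parity is computed from winding numbers, so it depends only on the topology of the
oriented vertical foliation. For $g\ge4$, each class consists of one
non-hyperelliptic component and at most one hyperelliptic component~\cite{KZ}.
For large $g$, each class has probability at least $1/3$ by~\cite{CMSZ}, and a
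hyperelliptic component has probability $O(1/g)$ by~\cite{AEZ}.

\subsection{Siegel-Veech constants}

Let $\La_{ij}(X)$ be the set of holonomies of saddle connections from the $i$th
zero to the $j$th. For a random surface of area $A$ in $\hh(\kappa)$, and every
Borel set $E$,
\begin{equation}\label{eq:sv}
\E\,\#\bigl(\La_{ij}(X)\cap E\bigr)\le k_ik_j\bigl(1+O(1/g)\bigr)\,|E|/A .
\end{equation}
This is the Siegel-Veech formula~\cite{Ve2}, together with the large genus
asymptotics of the constants of~\cite{EMZ}. See~\cite{Ag2,CMSZ} for $i\ne j$, and
Randecker~\cite[Theorem 10, Corollary 7.4 and (24)]{Ra} for the general case. We
count both orientations, which doubles the constant stated there for $i=j$. Summing
over $i$ and $j$, the intensity of $\La(X)$ is at most $n^2(1+O(1/n))/A$.

\section{Slits and rectangles}

\subsection{The rectangle graph}

Fix $\ell>0$. Call a surface $Y$ \emph{generic} if no nonzero class in
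$H_1(Y,\Sigma;\Z)$ has a period with imaginary part $0$, or with real part in
$\{0,\pm\ell\}$. Almost every surface is generic, and its vertical flow is then
minimal.

On a generic $Y$, draw a segment of length $\ell$ along each rightward prong. We
call these $n$ segments \emph{slits}. Each has a tip, an upper bank and a lower
bank. Next draw $2n$ vertical segments, called \emph{switches}, one for each
horizontal prong.
\begin{itemize}
\item[\tb] For a rightward prong, go up and down from the tip of its slit, until
first meeting a slit.
\item[\tb] For a leftward prong, go from the zero along the two adjacent vertical
prongs, until first meeting a slit.
\end{itemize}
The slits and switches cut $Y$ into rectangles. Each switch is a full side of one
\emph{large} rectangle, and has two \emph{small} rectangles on its other side. The
small ones are on the left for a rightward prong, and on the right for a leftward
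prong.

Let $G$ be the graph whose vertices are the switches and whose edges are the
rectangles, directed from left to right. It is trivalent, with $2n$ vertices and
$3n$ edges. It is connected, because the slits form disjoint trees. We include in
$G$ the vertical order of the two small rectangles at each switch, and the framing
if there is one. We use the same letter for a horizontal prong and its switch.

Let $w_e$ and $h_e$ be the width and height of the rectangle $e$. Along each bank
the widths add up to $\ell$. The heights form a \emph{circulation}, meaning that
inflow equals outflow at each vertex.

\begin{lemma}\label{lemma:coord}
\textup{(a)} For given $G$, the positive solutions $(w,h)$ of these linear
equations parametrize an open subset of the stratum. Lebesgue measure on the
solutions, normalized by the integer lattice, is the measure given by period
coordinates.

\textup{(b)} For each rectangle $e$, there is an immersed open box of width $\ell$
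and height $h_e$ containing no zero. There is also a saddle connection with
holonomy in $(-\ell,\ell)+ih_e$ joining the bases of the two slits that border $e$.
\end{lemma}

\begin{proof}
(a) Any positive solution gives rectangles which glue up to a surface, and the
rectangles can be recovered by drawing the slits. The decomposition of a generic
surface persists under perturbation. The real and imaginary parts of every period
are integer combinations of widths and of heights, respectively. Conversely, each
height is the imaginary part of a period, and each width is the real part of a
period plus an integer multiple of $\ell$. So the change of coordinates is affine
and unimodular.

(b) Write $e=[0,w_e]\times[0,h_e]$. An interior point of $e$ lies on no slit, so
the leftward segment of length $\ell$ from it meets no zero. Thus
$(-\ell,w_e)\times(0,h_e)$ immerses in $Y\setminus\Sigma$. The bases of the two
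slits lie on its bottom and top sides, at abscissas in $(-\ell,0]$.
\end{proof}

\subsection{Expansion}

For a set $S$ of vertices, let $\partial S$ be the set of edges with exactly one
endpoint in $S$. The following is proved in Appendix~\ref{appendix:cuts}.

\begin{Theorem}\label{theorem:expansion}
There is $c>0$ with the following property. Put $\alpha=c/\log n$. For every
stratum, every area and every $\ell$, with probability $1-O(n^{-2})$ we have
\begin{equation}\label{eq:expander}
\#\partial S\ge\alpha\,\#S\qquad\text{whenever }\#S\le n.
\end{equation}
\end{Theorem}

From now until the appendices, the slits have length $\ell=\rho$. We call a
rectangle \emph{thin} if its height is less than $3\rho$, and we let $\tau$ be the
number of thin rectangles. Put $T=\lceil C\log^3n\rceil$, with $C$ large.

\begin{lemma}\label{lemma:graph}
Suppose that $Y$ is generic and satisfies \eqref{eq:expander}.

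\textup{(a)} We have $\tau\le C\log n\cdot\#(\La(Y)\cap B_{4\rho})$.

\textup{(b)} If $\tau\le\alpha n/2$, then $G$ has a directed cycle on which all
heights are at least $2\rho$.

\textup{(c)} Any two vertices $a$, $b$ are joined by a random simple undirected
path of length at most $2T$, whose law depends only on $(G,a,b)$. The path uses an
edge $e$ with probability at most $\pi(a,e)+\pi(b,e)$, where the numbers
$\pi(a,e)\ge0$ satisfy $\sum_a\pi(a,e)\le T$.
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lemma:coord}(b), it suffices to show that at most $C\log n$
rectangles have the same height. Suppose that $q\ge2$ of them do. By genericity,
every circulation takes equal values on these edges, so they lie on exactly the
same cycles. The graph has no bridge, since it carries a positive circulation.
Removing the $q$ edges therefore leaves $q$ components, arranged in a circle.
Splitting this circle in half gives $2\ge\alpha\lfloor q/2\rfloor$.

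(b) Suppose there is no such cycle. Order the vertices so that all edges of height
at least $2\rho$ point forward, and let $S$ consist of the first $n$ vertices.
Every edge entering $S$ has height less than $2\rho$, so the inflow is less than
$2\rho\tau$. The outflow is at least $2\rho(\alpha n-\tau)$. The two are equal, so
$\tau>\alpha n/2$.

(c) By Cheeger's inequality~\cite{LP}, the lazy random walk on $G$ has spectral gap
at least $c\alpha^2$. So in $T$ steps it goes from any vertex to any other with
probability at least $1/(4n)$. As in Valiant's routing scheme~\cite{Va}, choose a
uniformly random vertex. Run walks of $T$ steps from $a$ and from $b$, conditioned
to end there. Join them and erase loops. Let $\pi(a,e)$ be the probability that the
walk from $a$ uses $e$. This is at most twice the probability for the unconditioned
walk. Since the uniform measure is stationary, $\sum_a\pi(a,e)\le 2T/3$.
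\end{proof}

\subsection{Opening a saddle connection}\label{subsec:opening}

Let $p$ be a pair consisting of an upward and a downward prong of $K$. Remove from
$K$ the two half-planes centered on these prongs. Glue the two rightward boundary
rays to form a ray $a$, and the two leftward ones to form a ray $b$. This gives a
new union of cones $K_p$, with $n-1$ prongs in each direction. There are two cases.
\begin{itemize}
\item[\tb] The prongs lie on different cones $i$ and $j$. These become one cone of
angle $2\pi(k_i+k_j-1)$, which contains $a$ and $b$.
\item[\tb] The prongs lie on the same cone $i$. It becomes two cones, of angles
$2\pi q$ and $2\pi(k_i-1-q)$, containing $a$ and $b$ respectively. Each value
$0\le q<k_i$ occurs for $k_i$ pairs.
\end{itemize}
We call $p$ \emph{admissible} if it is of the first kind, or of the second kind
with $2\le q\le k_i-3$. At least $n^2-4n$ of the $n^2$ pairs are admissible. For
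these, $K_p$ describes a stratum of genus $g$ or $g-1$ without marked points.

Fix an admissible $p$, and a rectangle graph $G$ framed by $K_p$. A \emph{route} is
a unit flow $\phi$ from $a$ to $b$ in $G$, with values in $\{0,\pm1\}$, such that
for all possible widths
\begin{equation}\label{eq:route}
\Bigl|\,\rho+\sum_e\phi_ew_e\Bigr|\le(2T+1)\rho .
\end{equation}
A simple path of length at most $2T$ gives a route, since $w_e\le\rho$. A generic
surface with graph $G$ is \emph{good} for $\phi$ if:
\begin{enumerate}
\item no thin rectangle lies in the support of $\phi$;
\item no thin rectangle borders a slit at angle at most $2\pi$ from $a$ or from $b$;
\item there is a directed cycle on which all heights are at least $2\rho$.
\end{enumerate}

\begin{Theorem}\label{theorem:opening}
Let $0<\delta<\rho$, and suppose that $A=1-(2T+1)\rho^2$ is positive. Fix $p$, $G$
and $\phi$. To each good surface $Y$ of area $A$ one can assign a surface $X$ of
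area one, framed by $K$, with a saddle connection $\gamma$ of holonomy $i\delta$,
so that the following hold.

\textup{(a)} The map $Y\mapsto(X,\gamma)$ is injective, and carries $\mu_A$ to the
restriction of $\mu^{i\delta}$ to its image. The pair $(X,\gamma)$ determines $p$
and $G$.

\textup{(b)} Apart from $\gamma$ and its reverse, the saddle connections of $X$
shorter than $\rho$ correspond bijectively to those of $Y$, with the same holonomy.

\textup{(c)} The class of $X$ depends only on $p$ and on the component of the
framed stratum containing $Y$.
\end{Theorem}

\subsection{Proof of Theorem~\ref{theorem:opening}}

Choose a directed cycle as in (3), by a rule depending only on the set of edges of
height less than $2\rho$. Let $\psi$ be its indicator function. Keep the widths,
and change the heights to
$$
h'=h+\delta\phi+t\psi,
\qquad\text{where}\qquad
\delta\Bigl(\rho+\sum_e\phi_ew_e\Bigr)+t\sum_e\psi_ew_e=(2T+1)\rho^2 .
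$$
By \eqref{eq:route}, $t\ge0$. By (1), heights less than $2\rho$ do not change, and
all other heights remain at least $2\rho$.

The vector $h'$ is a circulation except at $a$ and $b$. At each of these, the large
rectangle is now taller by $\delta$ than the two small ones together. Take a new
rectangle $e_0$, of width $\rho$ and height $\delta$. Insert its left side between
the two small rectangles at $b$, and its right side between the two small
rectangles at $a$. Cut open the slit $a$, and glue its upper and lower banks to the
top and bottom of $e_0$.

The result is a closed translation surface $X$ of area one. The right corners of
$e_0$ are regular points. Its left side is a saddle connection $\gamma$, of
holonomy $i\delta$. At the zeros we have exactly undone the operation of
\S\ref{subsec:opening}. So $X$ is framed by $K$, and the ends of $\gamma$ are the
prongs $p$.

\subsubsection*{The measure}
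The slits of $X$ are the top and bottom of $e_0$, together with the old slits other
than $a$. Drawing them recovers the rectangles, hence $G$, $w$ and $h'$. From $h'$
we read off the edges of height less than $2\rho$, hence $\psi$, then $t$, and then
$h$. So the map is injective.

As in Lemma~\ref{lemma:coord}(a), the numbers $(w,h')$ and the periods of $X$ are
affine functions of each other, with integer linear parts. The space of $(w,h')$
and the slice where $\gamma$ has holonomy $i\delta$ both have real dimension $2n$.
Hence $(w,h')$ are unimodular coordinates on this slice. For fixed $\psi$, the map
$(w,h)\mapsto(w,h')$ translates $h$ by a function of $w$. It therefore preserves
Lebesgue measure, and it adds a constant to the area. This proves (a).

\subsubsection*{The short saddle connections}
On either surface, let $U$ be the set of regular points joined to a slit by a
vertical segment of length less than $\rho$. We claim that $U$ contains the
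interior of every saddle connection shorter than $\rho$. This is clear for vertical
ones. Orient any other to the right, and take an interior point at displacement
$x+iy$ from its start. Suppose that the vertical segment from this point with
displacement $-iy$ meets no slit. Flowing the segment to the left for time $\rho$
sweeps out a closed box without zeros. But this box contains the start of the
saddle connection. This contradiction proves the claim.

The set $U$ is made of the rectangles of height less than $2\rho$, and of two
\emph{bands} of height $\rho$ in each of the other rectangles, along the top and
bottom. These pieces are the same in $X$ and $Y$, except for $e_0$. Their gluings
along the slits depend only on the widths.

Consider the gluings along a switch other than $a$ and $b$. If both small
rectangles have height less than $2\rho$, nothing has changed. Otherwise the large
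rectangle has two bands. Its lower band is glued to the lowest $\rho$ units of the
opposite side. This involves the height of the lower small rectangle only when that
height is less than $2\rho$, and then it has not changed. The same applies to the
upper band.

At $a$ and $b$, all the small rectangles have height at least $2\rho$, by (2). So
the bands of the large rectangle meet only the outer bands of the small ones, and
they do not meet $e_0$. Thus $U(X)$ is obtained from $U(Y)$ by inserting $e_0$ in
the slit $a$, with no other change.

Finally, (2) implies that the bands along the slit $a$ form a connected component
of $U(Y)$. It is the box $[0,\rho]\times(-\rho,\rho)$, with a single zero, at the
origin, removed. It contains no saddle connection. In $X$ it becomes
$[0,\rho]\times(-\rho,\rho+\delta)$, with zeros at $0$ and $i\delta$, and contains
only $\gamma$. This proves (b).

\subsubsection*{The class}
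Changing heights only stretches the vertical leaves. So the oriented vertical
foliation of $X$ is obtained, up to homeomorphism, as follows. Replace short
initial pieces of the prongs $a$ and $b$ of $Y$ by vertically foliated wedges, each
with a vertical base at the zero, and glue the two bases. This operation does not
involve $G$, $\phi$ or $\delta$. It is defined for every framed $Y$, generic or
not, and varies continuously with $Y$. The parity of the result is therefore
locally constant, which proves (c).\qed

\section{Resampling and Poisson approximation}

\subsection{The surface seen from a short saddle connection}

Here $X$ is random in the whole stratum. The next result says that, within each
class, the position of one short holonomy vector carries almost no information
about the others.

\begin{Theorem}\label{theorem:general}
There is an absolute constant $C_0$ with the following property. Let
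$\rho\ge1/(2n)$, and suppose that $\eta=C_0Dn\rho^2\log^5n$ is at most $1/2$. Let
$W\subset B_\rho^+$ be a Borel set, and put $M=n^2|W|$ and $\Xi=\La(X)\cap W$. For
each class $\pp$ there are measures $Q^\pp$ and $Q^\pp_v\le Q^\pp$, for $v\in W$, on
the finite subsets of $W$, such that
\begin{equation}\label{eq:lower}
\E\Bigl[\one_\pp\sum_{v\in\Xi}F(v,\Xi\setminus\{v\})\Bigr]
\ge n^2\int_W\int F(v,\zeta)\,dQ^\pp_v(\zeta)\,dv\qquad(F\ge0).
\end{equation}
Writing $\|\cdot\|$ for total mass, they satisfy
\begin{equation}\label{eq:masses}
\sum_\pp\|Q^\pp_v\|\ge1-\eta,\qquad
\sum_\pp\|Q^\pp\|\le1+\eta,\qquad
\sum_\pp\int\#\zeta\,dQ^\pp\le(1+\eta)M .
\end{equation}
\end{Theorem}

\begin{proof}
We construct the measures on finite subsets of $B_\rho$, and intersect with $W$ at
the end. Put $A=1-(2T+1)\rho^2$, so that $A^{n-1}=1-O(n\rho^2\log^3n)$. For each
admissible $p$, take the measure $\mu_A$ on surfaces $Y$ framed by $K_p$. Restrict
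it to the components which lead to $\pp$ in Theorem~\ref{theorem:opening}(c), and
push it forward by $Y\mapsto\La(Y)\cap B_\rho$. Let $Q^\pp$ be the sum of these
measures over $p$, divided by $n^2V(\kappa)$.

The two upper bounds in \eqref{eq:masses} follow from \eqref{eq:vol} and
\eqref{eq:sv}. Each framed component is a finite cover of an unframed one, so
$Q^\pp$ is invariant under rotations. It is therefore enough to construct $Q^\pp_v$
for $v=i\delta$, and then rotate.

For each graph satisfying \eqref{eq:expander}, choose a route as follows.
\begin{itemize}
\item[\tb] Suppose that $a$ and $b$ lie on one cone, of angle $2\pi k$ with
$k\le\sqrt n$. Go counterclockwise around the zero from $a$ to $b$, backward along
upper banks and forward along lower banks. A rectangle which is met twice is
crossed in opposite directions. The resulting flow has $\sum\phi_ew_e=-\rho$, so it
is a route.
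\item[\tb] In all other cases, use the random path of Lemma~\ref{lemma:graph}(c).
\end{itemize}
Define $Q^\pp_v$ in the same way as $Q^\pp$, but weight $Y$ by the probability
that it is good for the chosen route. The weight is zero if \eqref{eq:expander}
fails.

The law of the route depends only on $p$ and $G$, and different $(p,G)$ give
disjoint sets of pairs $(X,\gamma)$. By Theorem~\ref{theorem:opening}(a), the
measure obtained by opening, averaged over routes and summed over $(p,G)$, is at
most $\mu^v$. By Theorem~\ref{theorem:opening}(b), and since $Y$ has no vertical
saddle connection, $\gamma$ is the only saddle connection of $X$ with holonomy $v$.
Now \eqref{eq:lower} follows from \eqref{eq:campbell}.

It remains to bound the probability $\epsilon_p$ that a random $Y$ is discarded. By
Lemma~\ref{lemma:graph}(a) and \eqref{eq:sv},
\begin{equation}\label{eq:tau}
\E\bigl[\tau;\ \text{\eqref{eq:expander} holds}\bigr]\le Cn^2\rho^2\log n .
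\end{equation}
By Theorem~\ref{theorem:expansion}, Lemma~\ref{lemma:graph}(b) and Markov's
inequality, the probability that \eqref{eq:expander} or condition (3) fails is
$O(n\rho^2\log^2n)$.

For a route of the first kind, (1) or (2) can fail only if a thin rectangle borders
a slit at the zero carrying $a$. That zero is then an endpoint of a saddle
connection shorter than $4\rho$, by Lemma~\ref{lemma:coord}(b). By \eqref{eq:sv},
this has probability $O(kn\rho^2)$.

For a route of the second kind, let $2\pi k_a$ and $2\pi k_b$ be the angles of the
zeros carrying $a$ and $b$. Given the unframed surface and these zeros, $a$ is
uniform among $k_a$ prongs and $b$ is uniform among $k_b$ prongs. So a given
rectangle lies on the route with probability at most $T/k_a+T/k_b$. It borders one
of the slits in (2) with probability at most $6/k_a+4/k_b$. We sum over the thin
rectangles and use \eqref{eq:tau}.

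Altogether $\epsilon_p\le Cf_p\,n\rho^2\log^4n$, where, in the two cases of
\S\ref{subsec:opening},
$$
f_p=f(k_i+k_j-1)\quad\text{with }f(k)=\min(k,n/k),
\qquad\text{or}\qquad
f_p=\frac nq+\frac n{k_i-1-q}.
$$
We have $f(k_i+k_j-1)\le2f(k_i)+2f(k_j)$ and $\sum_ik_if(k_i)=nD$. So the pairs of
the first kind contribute at most $4D$ to $n^{-2}\sum_pf_p$. Those of the second
kind contribute $O(\log n)$. Hence $n^{-2}\sum_p\epsilon_p=O(Dn\rho^2\log^5n)$.
There are at least $n^2-4n$ admissible pairs, so \eqref{eq:vol} gives the first
bound in \eqref{eq:masses}.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:poisson}}

Put $\theta=Dn^3r^2|E|\log^5n$. We have $\theta\ge c/n$, and we may assume that
$\theta$ is small. Let $\rho=\theta^{-1/5}r$, and choose a Borel set $W$ with
$E\subset W\subset B_\rho^+$ and $|W|=\theta^{-2/5}|E|$. In the notation of
Theorem~\ref{theorem:general},
$$
M\ge1\qquad\text{and}\qquad \eta M=C_0\theta^{1/5}\le1/2 .
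$$
Let $N=\#\Xi$. By \eqref{eq:sv} and \eqref{eq:lower}, $|\E N-M|\le\eta M$.

\subsubsection*{The positions}
Fix a class $\pp$. Both sides of \eqref{eq:lower} define measures on pairs
$(v,\zeta)$. Call the left one $\mathsf C$. Their difference is a positive measure,
and summing over the classes shows that its mass is at most $2\eta M$. Similarly
$\|Q^\pp-Q^\pp_v\|\le2\eta$. So, in the total variation norm,
$$
\bigl\|\mathsf C-n^2\,dv\otimes Q^\pp\bigr\|\le4\eta M .
$$
Let $P_k$ be the measure on $W^k$ obtained by listing $\Xi$ in random order, on
the event that $X\in\pp$ and $N=k$. The part of $\mathsf C$ with $\#\zeta=k-1$
corresponds to $kP_k$. Let $R_i$ be the operator which replaces the $i$th
coordinate by an independent uniform point of $W$. It does not increase the norm,
and $R_1$ fixes $dv\otimes Q^\pp$. Since $P_k$ is symmetric, telescoping gives
$$
\sum_k\|P_k-R_1\cdots R_kP_k\|\le\sum_kk\,\|P_k-R_1P_k\|\le8\eta M .
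$$
Thus, conditionally on $\pp$, the set $\Xi$ is within $O(\eta M)$ of a set of $N$
independent uniform points of $W$.

\subsubsection*{The number of points}
For $k\ge1$, let $ku_k$ be the mass which the right side of \eqref{eq:lower},
summed over the classes, gives to $\{\#\zeta=k-1\}$. Then $u_k\le\Prob(N=k)$. By
\eqref{eq:masses}, $\sum ku_k\ge(1-\eta)M$ and $\sum k(k-1)u_k\le(1+\eta)M^2$. It
follows that
$$
\sum_k(k-M)^2u_k\le M+3\eta M^2\le3M,
\qquad
\sum_kk\bigl(\Prob(N=k)-u_k\bigr)\le2\eta M\le1 .
$$
Hence $\E(N-M)_+\le\sqrt{3M}+1$. Since $|\E N-M|\le1$, we get
$\E|N-M|=O(\sqrt M)$. The same holds conditionally on $\pp$, which has probability
at least $1/3$.

\subsubsection*{Restricting to $E$}
Let $\sigma=|E|/|W|=\theta^{2/5}$. Of $N$ independent uniform points of $W$, the
number in $E$ has the binomial law $\Bin(N,\sigma)$, and those points are uniform
in $E$. We use two standard bounds involving the Poisson law:
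$$
\TV\bigl(\Bin(N,\sigma),\Po(\sigma N)\bigr)\le\sigma,
\qquad
\TV\bigl(\Po(x),\Po(y)\bigr)\le|\sqrt x-\sqrt y\,| .
$$
Since $\sigma M=n^2|E|$, they give, conditionally on $\pp$,
$$
\TV\bigl(\La(X)\cap E,\ \Pi\cap E\bigr)
\le O(\eta M)+\sigma+\sqrt{\sigma/M}\;\E|N-M|=O(\theta^{1/5}).
$$
By \S\ref{subsec:components}, passing from $\pp$ to its non-hyperelliptic
component changes the law by $O(1/n)$.\qed

\subsection{Proof of Theorem~\ref{theorem:main}}

Put $t=10d$ and $\epsilon=(Dd^2/n)^{1/5}\log^2n$. We may assume that $\epsilon$ is
small. The scaled slopes in $(0,t]$ come from the triangle
$\{0<x\le1,\ 0<y\le2tx/n^2\}$, which has area $t/n^2$. A diagonal matrix in
$\SL(2,\R)$ moves this triangle into $B^+_{3\sqrt t/n}$, and preserves the laws of
$\La(X)$ and $\Pi$. By Theorem~\ref{theorem:poisson}, we can couple the scaled
slopes with a Poisson process of intensity one on $\R$, so that they agree on
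$(0,t]$ outside an event of probability $O(\epsilon/\log n)$.

Let $Z$ be the number of Poisson points in $(0,1]$. Since
$\E[Z;\,Z>\log n]=O(1/n)$, the expectation of $Z$ over the exceptional event is
$O(\epsilon)$. Also, $d$ independent exponential gaps add up to more than $9d$ with
probability at most $e^{-d}\le1/n$. Writing $\lambda$ for the denominator in
\eqref{eq:palm}, we obtain
\begin{equation}\label{eq:onesided}
\lambda\,\nu_d(J)\ge\Exp^{\otimes d}(J)-O(\epsilon)
\qquad\text{for every Borel set }J .
\end{equation}

In particular $\lambda\ge1-O(\epsilon)$ on each non-hyperelliptic component. By
\eqref{eq:sv}, the average of $\lambda$ over the stratum is at most $1+O(1/n)$. By
\S\ref{subsec:components}, it follows that $\lambda=1+O(\epsilon)$ on each of these
components. Applying \eqref{eq:onesided} to $J$ and to its complement proves the
first assertion. For the second, take $d=\lceil\log n\rceil$ and use
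$D\le\sqrt n$.\qed

\section{Further questions}

\subsection{Zeros of intermediate order}

When there are about $\sqrt g$ zeros of order about $\sqrt g$,
Theorem~\ref{theorem:poisson} reaches only the radius $g^{-7/8-\epsilon}$. The loss
comes from our estimate for thin rectangles near the zero carrying $a$.

\begin{ques}
Does Theorem~\ref{theorem:poisson} hold without the factor $D$?
\end{ques}

\subsection{Other invariant measures}

We have not treated the hyperelliptic components. They occupy too small a part of
the stratum for Theorem~\ref{theorem:expansion} to say anything about them.

\begin{ques}
Do the gaps become exponential in hyperelliptic components, and in all strata of
quadratic differentials, as the dimension grows?
\end{ques}

\noindent
The resampling argument uses little about the geometry, so the main task is to find
an analogue of Theorem~\ref{theorem:general}.

\appendix

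\section{Counting square-tiled surfaces}

A surface is \emph{rooted} if one rightward prong is distinguished. Rooted surfaces
have no automorphisms. For fixed $\kappa$, the number of square-tiled surfaces with
at most $N$ squares is asymptotic to the measure of the set of surfaces of area at
most $N$ (see~\cite{EO}). For rooted surfaces, this measure is
\begin{equation}\label{eq:rooted}
\frac n{n+1}\cdot\frac{V(\kappa)}{z(\kappa)}\,N^{n+1}.
\end{equation}
We need an upper bound which is uniform in $\kappa$ and $N$.

\begin{lemma}\label{lemma:count}
In any stratum, with marked points allowed, there are at most $CN^{n+1}/z(\kappa)$
square-tiled surfaces with at most $N$ squares whose horizontal cylinders all have
circumference at least $n^2$.
\end{lemma}

\begin{proof}
A rooted square-tiled surface is given by its rooted cylinder diagram, the heights
and twists of its $q$ cylinders, and the lengths of its $n$ horizontal saddle
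connections. Regard each saddle connection as an edge from the cylinder below it to
the cylinder above it. The lengths form a positive integer circulation $x$ on this
graph, which is therefore strongly connected. By an ear decomposition, the integer
circulations have a basis $c_1,\dots,c_{n-q+1}$ of simple directed cycles.

Fix an integer $j\ge1$. Keep the diagram and the heights. Replace $x$ by
$jx+\sum y_ic_i$, and replace each twist $t$ by $jt+y_t$, where all the $y$'s range
over $\{0,\dots,j-1\}$. This produces $j^{n+1}$ rooted surfaces, and each
determines the original one. A circumference $w\ge n^2$ becomes at most $j(w+n)$,
so the new surfaces have at most $jN(1+1/n)$ squares. Now let $j\to\infty$, and use
\eqref{eq:rooted} and $V(\kappa)\le C$.
\end{proof}

\section{The volume of surfaces with a small cut}\label{appendix:cuts}

We prove Theorem~\ref{theorem:expansion}. Stretching the two axes shows that the
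law of $G$ does not depend on $\ell$ or on the area.

Suppose that \eqref{eq:expander} fails. Choose $S$ with $\#S\le n$ minimizing
$\#\partial S/(\#S\cdot\#S^c)$. Both $S$ and $S^c$ are connected, since otherwise
one of their components would give a smaller ratio. Write $m=\#S$ and
$\beta=\#\partial S$. Then $1\le\beta<2\alpha m$. We call a set with these
properties a \emph{small cut}.

\subsection{Tall rectangles}

Take the area and $\ell$ equal to one. We claim that all heights are at most $n^4$,
with probability $1-O(n^{-2})$.

If not, Lemma~\ref{lemma:coord}(b) gives an immersed box $(0,1)\times(0,n^4)$
without zeros. The sub-box $(0,\frac12)\times(0,3)$ has area greater than one, so
two of its points have the same image. Let $u$ be their difference. By
continuation, any two points of the box which differ by $u$ have the same image.
Hence a vertical segment of length $n^4-3$ lies in a cylinder parallel to $u$, of
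circumference at most $|u|$. The cylinder has area at most one. So a saddle
connection on its boundary has holonomy $x+iy$ with $|x|\le1/(n^4-3)$ and
$|y|\le3$. The claim follows from \eqref{eq:sv}.

\subsection{Rounding}

Now take $\ell=n^{20}$, and consider rooted surfaces of area at most $\ell^2$. By
the claim, we may discard those with a height greater than $n^4\ell$. Fix a rooted
graph $G$.

The lattice of integer circulations on $G$ has a basis with entries $0,\pm1$. Every
edge lies on a simple directed cycle. Adding one such cycle for each edge gives an
integer circulation $h^0$ with entries in $[1,3n]$.

For the widths, regard each rectangle as an edge joining the two banks that it
borders. This is a bipartite graph, so the homogeneous width equations also have a
lattice basis with entries $0,\pm1$. The vector $w/\ell$ is a positive fractional
perfect matching, so by Birkhoff's theorem every edge lies in a perfect matching.
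Hence the width equations have an integer solution. Adding one matching for each
edge gives an integer vector $w^0$, with entries in $[1,3n]$ and all bank sums equal
to $3n$.

Tile the solution space by translates of the fundamental parallelepiped of these
bases. Send each $(w,h)$ to the corner of its tile, which moves each coordinate by
at most $n+1$. Then add $(n^4w^0,n^2h^0)$. We obtain a square-tiled surface which
has the graph $G$ for slits of length $\ell+3n^5$. All its widths are at least
$n^4/2$. The area has changed by $O(n^{10}\ell)$, so there are at most
$N=\ell^2(1+1/n)$ squares.

Each tile has volume one. By \eqref{eq:vol} and \eqref{eq:rooted}, the total
volume is at least $cN^{n+1}/z(\kappa)$. We will show that the number of the
resulting square-tiled surfaces which have a small cut with given $m$ and $\beta$
is at most
\begin{equation}\label{eq:goal}
n^{O(\beta)}\,2^{-m/2}\,N^{n+1}/z(\kappa).
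\end{equation}
Since $m>\beta\log n/(2c)$, the sum of $n^{O(\beta)}2^{-m/2}$ over all $m$ and
$\beta$ is $O(n^{-2})$, provided the constant $c$ in $\alpha$ is small. So
\eqref{eq:goal} implies the theorem.

\subsection{Cutting}

Let $Y$ be such a square-tiled surface, with a small cut $S$. Divide each rectangle
of $\partial S$ along a vertical lattice line, into two parts of width at least
$n^3$. The rectangles and parts attached to $S$ form a connected subsurface $Y_1$,
and those attached to $S^c$ form a connected subsurface $Y_2$.

Call a zero \emph{touched} if one of its slits contains an endpoint of a dividing
segment. At most $2\beta$ zeros are touched. The two banks of a slit meet at its
tip, so a slit containing no such endpoint has both banks in the same $Y_i$. Hence
the boundary of $Y_i$ consists of $O(\beta)$ horizontal and vertical segments.
Also, all the switches of an untouched zero lie on one side of the cut.

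In $Y_i$, the left-facing and right-facing boundary segments have the same total
length. Lay each family end to end, and glue one to the other. Do the same with the
horizontal segments. Mark the $O(\beta)$ points where the gluing breaks. We obtain a
closed connected square-tiled surface $\widehat Y_i$, with $N_i$ squares and $n_i$
rightward prongs. It has the following properties.
\begin{itemize}
\item[\tb] Its zeros and marked points are the untouched zeros in $Y_i$, and
$O(\beta)$ others. The angles of the others can be chosen in $n^{O(\beta)}$ ways.
\item[\tb] We have $n_1=m/2+O(\beta)$ and $n_2=n-m/2+O(\beta)$. Indeed, each
leftward prong in $S$ accounts for an angle $2\pi$ at the zeros. The numbers of
leftward and rightward prongs in $S$ differ by at most $\beta$, as one sees by
counting the edges entering and leaving $S$.
\item[\tb] Its horizontal cylinders have circumference at least $n^3\ge n_i^2$, so
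Lemma~\ref{lemma:count} applies.
\item[\tb] The rooted surface $Y$ is recovered from $\widehat Y_1$ and
$\widehat Y_2$ by cutting and regluing along $O(\beta)$ lattice segments. There are
at most $N^{O(\beta)}=n^{O(\beta)}$ ways to do this.
\end{itemize}

\subsection{Summation}

Fix $N_1$, and the set $Z$ of untouched zeros. There are $n^{O(\beta)}$ choices.
For a set $I$ of zeros, let $z(I)$ be the value of $z$ on the corresponding sublist
of $\kappa$. Adding a zero to a list never decreases $z$, and multiplies it by at
most the number of rightward prongs of the enlarged list. In particular
$z(\kappa)\le n^{2\beta}z(Z)$.

Let $I$ be the set of untouched zeros in $Y_1$, let $I'=Z\setminus I$, and put
$x=N_1/N$. Both $x$ and $1-x$ are at least $1/N$. By Lemma~\ref{lemma:count}, the
number of surfaces $Y$ with a given list of angles in $I$ is at most
$$
n^{O(\beta)}\,\frac{N^{n+1}}{z(I)\,z(I')}\;x^{m/2}(1-x)^{(2n-m)/2}.
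$$
Each zero of $Y$ has at least four switches. So $\#I\le m/4$ and
$\#I'\le(2n-m)/4$. Since also $2n-m\ge m$,
$$
x^{m/2}(1-x)^{(2n-m)/2}
\le x^{\#I}(1-x)^{\#I'}\bigl(x(1-x)\bigr)^{m/4}
\le 2^{-m/2}\,x^{\#I}(1-x)^{\#I'}.
$$
Exactly $z(Z)/(z(I)z(I'))$ subsets of $Z$ have the same list of angles as $I$. The
sum over all lists is therefore at most
$$
n^{O(\beta)}\,2^{-m/2}\,\frac{N^{n+1}}{z(Z)}
\sum_{I\subset Z}x^{\#I}(1-x)^{\#I'}
=n^{O(\beta)}\,2^{-m/2}\,\frac{N^{n+1}}{z(Z)} .
$$
This gives \eqref{eq:goal}, and proves Theorem~\ref{theorem:expansion}.\qed

\end{document}
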